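\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Unique continuation and the singular part of branch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the branch set of a $C^{1,\mu}$ harmonic two-valued function of $n$ variables is a real analytic submanifold, with locally constant frequency, outside a closed set of Hausdorff dimension at most $n-3$. The bound is sharp and establishes, for this class of functions, the strong form of a conjecture of Krummel. The main step is a unique continuation theorem at branch points where the function can be approximated to infinite order by solutions of constant frequency. As an application, the free boundary in the Signorini problem with zero obstacle is real analytic outside a set of dimension at most $n-3$.
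\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subseteq\R^n$, $n\ge3$, be open and connected, and let $\mathcal A_2(\R^m)$ be the space of unordered pairs of points of $\R^m$. The branch set $\B_u$ of a map $u:\Omega\to\mathcal A_2(\R^m)$ consists of the points with no neighbourhood on which the values of $u$ are given by two $C^1$ functions. This paper concerns the following class.

\medskip
\noindent\textbf{$C^{1,\mu}$ harmonic two-valued functions.} These are the maps $u\in C^{1,\mu}(\Omega;\mathcal A_2(\R^m))$, $\mu\in(0,1)$, given near each point of $\Omega\setminus\B_u$ by two harmonic functions. Subtracting the average, we always assume that $u=\{\pm u_1\}$ is symmetric and not identically zero.
\medskip

Almgren's frequency function and the frequency of $u$ at $Y$ are
\[
N_{u,Y}(\rho)=\frac{\rho\int_{B_\rho(Y)}|Du|^2}{\int_{\partial B_\rho(Y)}|u|^2},\qquad \N_u(Y)=\lim_{\rho\downarrow0}N_{u,Y}(\rho).
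\]
Simon and Wickramasekera \cite{SW} proved that $\dim\B_u\le n-2$, and Krummel and Wickramasekera \cite{KW} that $\B_u$ is countably $(n-2)$-rectifiable. Let $\mathcal J_u$ be the set of branch points near which $\N_u|_{\B_u}$ is not constant. Krummel \cite{Kr} showed that $\B_u\setminus\mathcal J_u$ is a real analytic submanifold, dense in $\B_u$. He conjectured that $\mathcal H^{n-2}(\mathcal J_u)=0$, or even that $\dim\mathcal J_u\le n-3$.

Li, Parise and Zhang \cite{LPZ} recently proved analyticity near points of lowest frequency for $\Z_2$-harmonic spinors with analytic ambient data, and asked the same two questions in that setting. For a metric that is only smooth, the irregular part of the branch set can be a Cantor set \cite{CH}. To our knowledge even the measure zero statement has remained open for the class above. We prove the dimension bound.

\begin{thm}\label{main}
Let $u$ be a $C^{1,\mu}$ harmonic two-valued function. There is a relatively closed set $\mathcal S_u\subseteq\B_u$ with $\dim\mathcal S_u\le n-3$ such that, near each point of $\B_u\setminus\mathcal S_u$, the branch set coincides with $\{u=Du=0\}$ and is a real analytic $(n-2)$-dimensional submanifold on which $\N_u$ is a constant in $\{\frac32,\frac52,\dots\}$. In particular
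\[
\dim\mathcal J_u\le n-3 .
\]
\end{thm}

The bound is attained: for $u=\{\pm x_3\Re(x_1+ix_2)^{3/2}\}$ we have $\mathcal J_u=\{x_1=x_2=x_3=0\}$. The examples of Taubes and Wu \cite{TW}, multiplied by $\R^{n-3}$, show that $\B_u$ can also fail to be a manifold along a set of dimension $n-3$.

\begin{cor}\label{signorini}
Let $v\not\equiv0$ solve the Signorini problem with zero obstacle in $B_1\subset\R^n$, with $v$ even in $x_n$. Outside a closed set of dimension at most $n-3$, the free boundary is a real analytic $(n-2)$-dimensional submanifold. The free boundary points of odd frequency form a set of dimension at most $n-3$.
\end{cor}

Analyticity was known at points of frequency $3/2$ \cite{KPS}. Franceschini and Serra \cite{FrS} obtained a $C^{1,1}$-type description outside a set of dimension $n-3$. The last statement of the corollary is sharp by the example of Fern\'andez-Real \cite{FR}.

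The conjecture in \cite{Kr} was also made for Dirichlet energy minimizers and for area-stationary graphs. We do not settle those cases, since we rely on a maximum principle for derivatives of $u$.

Theorem \ref{main} follows from two results about a real valued $u$ and a fixed $k\ge3/2$ with $2k\in\Z$. Roughly, a branch point $Y$ of frequency $k$ is \emph{$N$-flat} if in each small ball $B_\rho(Y)$ the function $u$ agrees, up to errors $O(\rho^N)$, with a harmonic function vanishing to order $k$ along an analytic submanifold of codimension two. The approximation may change with $\rho$; see Definition \ref{flatdef}.

\begin{thm}\label{generic}
For every $N$, the branch points of frequency $k$ that are not $N$-flat form a set of dimension at most $n-3$.
\end{thm}

The coefficients of order below $k-1$ in the expansion of an approximating function are analytic, and they nearly vanish at branch points of frequency $k$. At each scale, then, either these points lie near an analytic set of dimension $n-3$, or the approximation improves. Expanding to higher order outside a small set is an idea from the obstacle problem \cite{FiS,FZ,FrS}. The linear expansion, and the correction of the submanifold by a Newton step, are as in Donaldson's deformation theory \cite{Do}.

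\begin{thm}\label{ucp}
If a branch point $Y$ of frequency $k$ is $N$-flat for every $N$, then $k\notin\Z$. Moreover, near $Y$ the set $\B_u$ coincides with $\{u=Du=0\}$ and is a real analytic $(n-2)$-dimensional submanifold on which $\N_u=k$.
\end{thm}

We show that the logarithm of the best approximation error is almost convex in $\log\rho$, which excludes decay of infinite order. If $k\notin\Z$, the linearization error is superlinear and an almost sharp three circles inequality suffices. If $k\in\Z$, small pieces of the branch set produce a logarithmic potential that is only slightly smaller than the linear term. We show that this potential has a favourable sign, and control it by a weighted estimate. Complex scaling and Carleman's extrapolation formula, both classical, are the analytic tools. The analyticity theorem of \cite{Kr} is not used.

\section{Frequency functions and blow-ups}

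We use the following facts from \cite[Sections 2--4]{SW} and \cite[Section 3]{KW}; see also \cite[Section 2]{Kr}.
\begin{enumerate}
\item[(F1)] On $\B_u$ we have $u=Du=0$ and $\N_u\ge3/2$. Also $\dim\B_u\le n-2$.
\item[(F2)] $\sup_{B_{\rho/2}}|Du|\le C\rho^{-1}\sup_{B_\rho}|u|$. Bounded sequences subconverge in $C^1_{\rm loc}$ within the class, or to zero.
\item[(F3)] $N_{u,Y}$ is nondecreasing, and is constant only if $u$ is homogeneous about $Y$. Frequency is upper semicontinuous in $(u,Y)$ and equals the order of vanishing, with $\sup_{B_\rho(Y)}|u|\le C(\rho/\rho')^{\N_u(Y)}\sup_{B_{\rho'}(Y)}|u|$ for $\rho\le\rho'$.
\item[(F4)] A blow-up $\varphi$ of $u$ at $Y\in\B_u$ is homogeneous of degree $\N_u(Y)$. The points where $\N_\varphi\ge\N_u(Y)$ form a subspace of dimension at most $n-2$. If the dimension is $n-2$, then after a rotation $\varphi=\{\pm\Re(c(x_1+ix_2)^k)\}$ with $2k\in\Z$. The branch points with $2\N_u\notin\Z$ form a set of dimension at most $n-3$.
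\end{enumerate}

The first lemma extends an observation made for $|Du|^2$ in \cite[Lemma 2.1]{SW}.

\begin{lemma}\label{sub}
If $D_y$ denotes the gradient along a subspace, then $|D_yu|$ and $|(X-X_0)\cdot Du-ku|$ are subharmonic.
\end{lemma}
\begin{proof}
Both are continuous and nonnegative, vanish on $\B_u$, and are locally norms of harmonic functions elsewhere.
\end{proof}

\begin{lemma}\label{sep}
Let $u$ be real valued, and let $f$ be harmonic on $B_1$ with $|f|\le1/c$ and $|Df|\ge c$. If $\big||u|-|f|\big|\le A$ and $A$ is small depending on $n$ and $c$, then $u=\{\pm(f+w)\}$ on $B_{1/2}$, with $w$ harmonic and $|w|+|Dw|\le CA$.
\end{lemma}
\begin{proof}
By (F2) and compactness, $Du\neq0$ on $B_{7/8}$, and the decomposition holds there with $w$ small in $C^1$. Now $|w|\le A$ wherever $|2f+w|>A$. Since $|D(2f+w)|\ge c$, every point of $B_{3/4}$ lies within $CA$ of such a point. Hence $|w|\le CA$ on $B_{3/4}$, and interior estimates finish the proof.
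\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For real valued $u$, let $\mathcal S_u$ be the set of branch points near which the stated description fails. It is relatively closed. By (F4) and Theorems \ref{generic} and \ref{ucp}, it lies in a countable union of sets of dimension at most $n-3$.

In general, every nonzero component $u^i$ has $\B_{u^i}=\B_u$. Indeed, if $u^i=\{\pm f\}$ on a ball, then $f$ selects a harmonic branch of $u$ off $\B_u$, and by (F1) this branch extends by zero to a $C^1$ function. Since $\N_u=\min_i\N_{u^i}$, we may take $\mathcal S_u=\bigcup_i\mathcal S_{u^i}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signorini}]
The function $u=\{\pm v\}$ is $C^{1,1/2}$ by \cite{AC}. It belongs to our class, because a $C^1$ function that is harmonic off its zero set is harmonic (Rad\'o's theorem). The free boundary contains $\B_u$ and is contained in $\{u=Du=0\}$, so Theorem \ref{main} applies at branch points.

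Near any other free boundary point, $u=\{\pm f\}$ with $f$ harmonic and $f^2$ even in $x_n$. If $f$ were odd, $v$ would vanish on $\{x_n=0\}$ nearby. So $f$ is even and $v=\pm f$. The free boundary is then locally the zero set of a nonzero, nonnegative analytic function on $\R^{n-1}$, and the frequency is even. Such a zero set is an analytic hypersurface outside a set of dimension at most $n-3$.
\end{proof}

\section{Harmonic functions branched along an analytic axis}

From now on $u$ is real valued and $k$ is fixed. We write $d=n-2$, $X=(x,y)\in\R^2\times\R^d$, $z=x_1+ix_2=re^{i\phi}$ and $P_0=z^k+\bar z^k$. The index $j$ runs over the nonnegative elements of $k+\Z$. Put $\theta=1/(200k^2)$.

A small constant $\eta$ is fixed in Section \ref{last}, and $\kappa$ is then taken small. Constants $C,c$ may depend on $n,k,\eta$. The number $\eps$ is always sufficiently small, and $L=\log(1/\eps)$. A \emph{margin} is a number $s\in[L^{-C},1/2]$, so that powers of $1/s$ are absorbed by any positive power of $\eps$.

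For a large $K=K(n)$, let
\begin{gather*}
\Sigma=\{\Re\lambda>\eta|\Im\lambda|\}\cup\{0\},\qquad
\D_0=\{y\in\C^d:|\Re y|+K|\Im y|<1\},\\
\D=\bigcup_{\lambda\in\Sigma}e^{-\lambda}\D_0 .
\end{gather*}
The set $\D$ is open and star-shaped. It lies between the complex balls of radii $1/2K$ and $1$, and $\operatorname{dist}((1-s)\D,\partial\D)\ge cs$. Moreover
\begin{equation}\label{rot}
e^{-\lambda}\D\subseteq\D\quad\text{if }\Re\lambda>\min\{\eta|\Im\lambda|,\log2K\}.
\end{equation}

An \emph{axis} is a holomorphic map $\gamma:\D\to\C^2$, real on $\R^d$, whose derivatives of orders one to three are bounded by $\kappa$. Write $X(y)=(\gamma(y),y)$ and let $\Gamma$ be the real graph. The columns $\mathbf n_1,\mathbf n_2$ of $\binom{I}{-D\gamma^T}(I+D\gamma D\gamma^T)^{-1/2}$ form a normal frame. We use the Fermi coordinates
\[
\Psi(x,y)=X(y)+x_1\mathbf n_1(y)+x_2\mathbf n_2(y),
\]
in which $r$ is the distance to $\Gamma$. The metric is holomorphic and within $C\kappa$ of the Euclidean one, and the Laplacian is
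\begin{equation}\label{lap}
\mathcal L=\Delta_x+\mathbf b\cdot\partial_x+\mathcal Q(\partial_y,\partial_\phi).
\end{equation}
Here $\mathbf b=O(\kappa)$, the operator $\mathcal Q$ has second order, and all coefficients are analytic in $(x,y)$.

A \emph{regular solution} is a bounded harmonic function on $\Psi(B_1)\setminus\Gamma$ that is multiplied by $(-1)^{2k}$ on going once around $\Gamma$. It has locally finite energy. If $k\in\Z$ it is harmonic across $\Gamma$. If $k\notin\Z$, functions with this monodromy satisfy Hardy's inequality $\|f/r\|_2\le2\|Df\|_2$. In both cases we have Kato's inequality $\Delta|f|\ge-|\Delta f|$.

\begin{lemma}\label{ext}
Let $h$ be a regular solution with $\|h\|_{L^2}\le1$, and let $H=h\circ\Psi$. For $\lambda\in\Sigma$ with $\Re\lambda\le\log4K$, the function $H_\lambda(X)=H(e^{-\lambda}X)$ extends holomorphically in $(\lambda,y)$ to
\[
x\in\R^2\setminus\{0\},\qquad |(x,\Re y)|+K|\Im y|<1-s,
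\]
with bound $s^{-C}$. For each $M\in k+\Z$ there is an expansion, valid also for $H_\lambda$,
\begin{equation}\label{expansion}
H=\sum_{p+p'\le M}c_{pp'}(y)z^p\bar z^{p'}+O(s^{-C}r^{M+1}),
\end{equation}
which may be differentiated by $r\partial_x$ and $\partial_y$. Here $p,p'\ge0$, $p+p'\in k+\Z$, one of $p,p'$ is an integer, and $C$ also depends on $M$. The coefficients are holomorphic on $\D$ and bounded by $s^{-C}$ on $(1-s)\D$.

Write $a_j=c_{j0}$ and $a_{-j}=c_{0j}$. If $pp'\ne0$, then $c_{pp'}$ is a linear differential expression in the $a_{\pm j}$ with $j<p+p'$.
\end{lemma}

\begin{proof}
After shrinking the ball by a multiple of $s$ and rescaling, we may assume $\|H\|_{W^{1,2}}\le s^{-C}$.

\emph{Step 1: complex dilation.} Write $X=e^{-t}\omega$ with $\omega\in S^{n-1}$, and fix $t_0>0$. Let $\zeta(t)=\lambda t/t_0$ for $t\le t_0$, and $\zeta(t)=\lambda+t-t_0$ for $t\ge t_0$. For real $\lambda>0$, the function $U=e^{-d\zeta/2}H(e^{-\zeta}\omega)$ solves a Dirichlet problem on $(0,\infty)\times S^{n-1}$, with data independent of $\lambda$. Its form is
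\[
\int\zeta'^{-1}U_t\bar V_t+\zeta'\big(\nabla U\cdot\nabla\bar V+\tfrac{d^2}4U\bar V\big)
\]
plus a term bounded by $C(n)\kappa\|U\|\|V\|$, where
\[
\|U\|^2=\int|\zeta'|^{-1}|U_t|^2+|\zeta'|(|\nabla U|^2+|U|^2).
\]
The form is holomorphic in $\lambda\in\Sigma\setminus\{0\}$. It is coercive there, because $\Re\zeta'\ge\eta|\zeta'|/2$ and $\kappa\ll\eta$. By Lax--Milgram the solution depends holomorphically on $\lambda$. Its restriction to $t\ge t_0$ continues $H_\lambda$, independently of $t_0$. Taking $t_0=|\lambda|$ bounds $H_\lambda$ in $W^{1,2}(B_1)$.

\emph{Step 2: complex translation.} Pull back the equation for $H_\lambda$ by
\[
X\mapsto X+(0,y')\min\{1,(1-|X|)/t_0\},\qquad y'\in t_0\D_0,\quad|y'|<t_0/K.
\]
This map fixes $\partial B_1$, takes $y$ into $\D_0$, and has differential within $1/K$ of the identity. The Dirichlet problem is again coercive and holomorphic in $y'$. This gives the extension in $y$. By Cauchy's estimates, each $y$-derivative is bounded by $s^{-C}$ in $W^{1,2}$ on slices $y=\text{const}$. Elliptic estimates, together with Hardy's inequality if $k\notin\Z$, then bound all derivatives in $r\partial_x$ and $\partial_y$ pointwise.

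\emph{Step 3: the expansion.} If $k\in\Z$, use Taylor's formula and \eqref{lap}. Otherwise suppose inductively that subtracting finitely many monomials leaves a remainder $O(r^m)$, with $m\ge0$ an integer. By \eqref{lap}, $\Delta_x$ of the remainder is a sum of monomials plus $O(r^{m-1})$. Remove the monomials using
\[
\Delta_x(z^{p+1}\bar z^{p'+1})=4(p+1)(p'+1)z^p\bar z^{p'};
\]
the exponents that occur are at least $-1/2$. No angular frequency is an integer, so separation of variables leaves multiples of $z^{m+1/2}$ and $\bar z^{m+1/2}$, plus $O(r^{m+1})$. This proves \eqref{expansion} and the statement about $c_{pp'}$.

We have now continued $c_{pp'}(e^{-\lambda}y)$ holomorphically to $\Sigma\times\D_0$; when $\Re\lambda>\log2K$ the point $e^{-\lambda}y$ already lies in $\D_0$. The result depends only on $e^{-\lambda}y$, by uniqueness of continuation along the ray from the origin.
\end{proof}

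We call $a_{\pm k}$ the \emph{leading coefficients}. The next lemma describes the effect of moving the axis.

\begin{lemma}\label{move}
Let $h$ be a regular solution for $\gamma$, with $|h|\le C$ and $|a_{\pm j}|\le\eps$ on $\D$ for $j\le k-1$. Let $\gamma'$ be an axis with $|\gamma'-\gamma|\le\eps$, and put $e_\pm=(\gamma'-\gamma,0)\cdot(\mathbf n_1\pm i\mathbf n_2)$. For each margin $s$ there is a regular solution $h'$ on $\Psi'(B_{1-s})$ such that $\big||h'|-|h|\big|\le\eps^{5/4}$, and $|h'-h|\le\eps^{5/4}$ where $r\ge L^C\eps$. On $(1-s)\D$,
\begin{gather*}
a'_{\pm j}=a_{\pm j}+O(\eps^{5/4})\quad(j\le k-2),\qquad a'_{\pm k}=a_{\pm k}+O(s^{-C}\eps),\\
a'_{\pm(k-1)}=a_{\pm(k-1)}+ka_{\pm k}e_\pm+O(\eps^{5/4}).
\end{gather*}
\end{lemma}

\begin{proof}
We shrink the domain by small multiples of $s$ as needed. Put $\xi=L^C\eps$. We have $\Psi^{-1}\circ\Psi'=\mathrm{id}+V+O(\xi^2)$, where $V=O(s^{-C}\eps)$ is holomorphic and its $z,\bar z$ components at $x=0$ are $e_\pm$. By interior analyticity, $\hat H=h\circ\Psi'$ is defined for $r\ge\xi$ on the complex region of Lemma \ref{ext}. There it solves $\mathcal L'\hat H=0$, and
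\begin{equation}\label{taylor}
\hat H=H+V\cdot DH+O(L^C\xi^2r^{-2}).
\end{equation}

If $k\in\Z$, take $h'=h$. Otherwise let $\chi(r)$ increase from $0$ to $1$ on $[\xi,2\xi]$, and let $H'=h'\circ\Psi'$ be the regular solution with boundary values $\chi\hat H$. Since $h=O(L^C(\eps r^{1/2}+r^k))$, the function $\mathcal L'(\chi\hat H)$ is $O(L^C\xi^{-1/2})$, and it is supported in $\xi\le r\le2\xi$. Kato's inequality gives $|H'-\chi\hat H|\le L^C\xi^{3/2}$. This proves the real estimates.

Now apply the same cutoff after each of the two deformations in Lemma \ref{ext}. By Hardy's inequality the right side has $W^{-1,2}$ norm at most $L^C\xi^{3/2}$. Coercivity, used first in Step 1 and then in Step 2, and interior estimates give
\begin{equation}\label{cplx}
|H'-\hat H|\le L^Cr^{-C'}\xi^{3/2}\qquad(r\ge C\xi)
\end{equation}
on the complex region, with $C'=C'(n)$.

In both cases, insert \eqref{expansion} into \eqref{taylor} and \eqref{cplx}, and compare the finitely many monomials on $r_0\le r\le2r_0$. Take $r_0=\eps^{1/(8(C'+k+2))}$, and then $M$ so large that $r_0^{M-k}\le\eps^2$. The coefficients of degree at most $k$ in $H'$ and in $H+V\cdot DH$ then agree up to $\eps^{5/4}$. Finally, the terms of $V\cdot DH$ of degree at most $k-1$ have coefficients $O(L^C\eps^2)$, except for $ka_ke_+z^{k-1}$ and $ka_{-k}e_-\bar z^{k-1}$.
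\end{proof}

\section{A priori estimates}

\begin{defn}\label{modeldef}
An \emph{$\eps$-model} for $u$ at $(Y,\rho)$, where $Y=(x_0,y_0)$, consists of an axis $\gamma$ on $y_0+\rho\D$ and a regular solution $h$ on $\Psi(B_\rho(0,y_0))$ with the following properties.
\begin{enumerate}
\item[(i)] The \emph{tilt}, defined as the supremum of $|a_{\pm k}-1|$ and of $\rho^{l-1}|D^l\gamma|$ for $l=1,2,3$, is at most $\kappa$.
\item[(ii)] $\rho^j|a_{\pm j}|\le\eps$ on $y_0+\rho\D$ for $j\le k-1$.
\item[(iii)] $\big||u|-|h|\big|\le\eps$ and $|\gamma(y_0)-x_0|\le2\eps^{1/k}$.
\item[(iv)] Where $r>\eps^{1/k}$, we have $u=\{\pm(h+w)\}$ with $w$ harmonic and $|w|\le\eps$.
\end{enumerate}
We call $w$ the \emph{remainder} and $\eps\rho^{-k}$ the \emph{excess}.
\end{defn}

An $\eps$-model remains a model if $\eps$ is increased or $\rho$ is decreased. It can also be restricted to a smaller ball about a nearby branch point, since by (iv) branch points lie in $\{r\le\eps^{1/k}\}$. The excess and the tilt are invariant under the rescaling $\rho^{-k}u(Y+\rho X)$.

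\begin{defn}\label{flatdef}
A branch point $Y$ is \emph{$N$-flat} if the following holds after a rigid motion and multiplication of $u$ by a constant. We have $Y=0$ and $|u|=|P_0|+o(|X|^k)$, and for all small $\rho$ there is an $O(\rho^N)$-model at $(0,\rho)$ with tilt $O(\rho)$.
\end{defn}

The normalization is unique up to symmetries of $\{\pm P_0\}$, which carry models to models. It is therefore the same for all $N$.

We assume throughout that $|u|\le C(n,k)|X-Y|^k$ on $B_{4\rho}(Y)$. This will hold by (F3). The models to which we apply the lemmas have tilt at most $\kappa/2$, which leaves room for the small corrections below.

In the rest of this section $(\gamma,h)$ is an $\eps$-model at $(0,1)$ and $s$ is a margin. We set $a_0=0$ if $k\notin\Z$. By Lemma \ref{ext}, on $\Psi(B_{1-s})$,
\begin{equation}\label{lead}
h=2\Re(a_kz^k)+a_0+O\big(s^{-C}(\eps r^{1/2}+r^{k+1})\big).
\end{equation}
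Put
\[
\varrho=\eps^{2/(2k+1)},\quad q=\varrho^{1/6k},\quad R=q\varrho,\quad R'=q^2\varrho,\quad\eps_1=\eps^{1+5\theta}.
\]
Then $\eps^{1/k}=q^3\varrho$ and $L^C\eps q^{1/4}\le\eps_1$. If $k\in\Z$, let $\alpha(y)$ and $b(y)$ be the averages of $w+a_0$ and of $r\partial_rw$ over the circle $r=R$. Otherwise let $\alpha=b=0$.

\begin{lemma}\label{tube}
For $|y|\le1-s$:
\begin{enumerate}
\item[(i)] if $R'\le r\le2R$, then $w+a_0=\alpha+b\log(r/R)+O(\eps_1)$ and $r\partial_rw=b+O(\eps_1)$;
\item[(ii)] $|b|\le CL^{-1}(|\alpha|+\eps_1)$ and $\alpha b\ge cLb^2-C\eps\eps_1$;
\item[(iii)] if $r\le R$, then $\big||u|-|h|\big|\le C(|\alpha|+|a_0|+\eps_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y$. Use Euclidean coordinates $(x,y')$ centred at $X(y)$, with $x$ in the normal plane, and let $P=2\Re(a_k(y)z^k)$. Since $\varrho^{k+1}=\eps\varrho^{1/2}$, \eqref{lead} gives $\big||u|-|P|\big|\le3\eps$ on $B_\varrho$.

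By Lemma \ref{sep}, in $B_{7\varrho/8}$ we have $u=\{\pm(P+\tilde w)\}$ for $r\ge Cq^3\varrho$, with $|\tilde w|+r|D\tilde w|\le C\eps$. For smaller $r$, (F2) gives $|u|+q^3\varrho|Du|\le C\eps$. On $\{y'=0\}$, the difference $\tilde w-w-a_0$ and its derivative $r\partial_r$ are $O(L^C\eps\varrho^{1/2})$.

These bounds give $|D_{y'}u|\le C\eps/r$, which is integrable. So Lemma \ref{sub} and the mean value inequality yield
\begin{equation}\label{dy}
|D_{y'}u|\le C\eps/\varrho\quad\text{on }B_{3\varrho/4}.
\end{equation}
Hence $|\Delta_x\tilde w|\le C\eps/(\varrho r)$. On the planar annulus $Cq^3\varrho\le r\le q^{1/2}\varrho$, it follows that $\tilde w$ differs from its harmonic replacement by at most $C\eps q^{1/2}$. Expanding the replacement in a Fourier series proves (i), with error $C\eps q^{1/4}$. There is no zero mode if $k\notin\Z$.

Next, $|X\cdot Du-ku|$ is subharmonic and at most $C\eps$ on $B_{3\varrho/4}$. Apply the maximum principle on the cylinder $\{r\le R,\ |y'|\le q^{2/3}\varrho\}$, with the harmonic barrier
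\[
C\eps\,(q^{2/3}\varrho)^{-2}\big(|y'|^2+\tfrac d2(R^2-r^2)\big).
\]
On the side $r=R$, (i) and \eqref{dy} show that the function is at most $|k\alpha-b|+C\eps_1$. We obtain
\begin{equation}\label{euler}
|r\partial_ru-ku|\le|k\alpha-b|+C\eps_1\qquad(y'=0,\ r\le R).
\end{equation}
At $r=R'$, with $p=k\alpha-b$, this reads $|p-kb\log(1/q)|\le|p|+C\eps_1$. Since $\log(1/q)=cL$, the first part of (ii) follows. Squaring gives $pb\ge cLb^2-C\eps\eps_1$, and $k\alpha b\ge pb$ gives the second part. For (iii), use \eqref{euler} to integrate $\partial_r(r^{-k}|u|)$ inward from $r=R$.
\end{proof}

Extend $b$ by zero to $|y|>1-s$. Choose $c_n>0$ so that the potential $Sb$ below has Laplacian $2\pi b\,\mathcal H^d|_\Gamma$, and define
\[
Sb(X)=-c_n\int_\Gamma\frac{b(X')\,d\mathcal H^d}{|X-X'|^d},\qquad
G_Rb(y)=c_n\int_\Gamma\frac{b(X')\,d\mathcal H^d}{(|X(y)-X'|^2+R^2)^{d/2}}.
\]

\begin{lemma}\label{refine}
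There is a regular solution $h_1$ on $\Psi(B_{1-s})$ with $\|h_1-h\|_{L^2}\le C\eps$ and
\begin{equation}\label{pot}
h+w=h_1+Sb+O(\eps^{1+4\theta})\qquad(r\ge R).
\end{equation}
If $k\in\Z$, then for $|y|\le1-2s$,
\begin{equation}\label{alpha}
\alpha(y)=h_1(X(y))-G_Rb(y)+O(\eps^{1+4\theta}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(r)$ increase from $0$ to $1$ on $[R',2R']$, and put $F=\Delta(\chi w)=w\Delta\chi+2\chi'\partial_rw$. If $k\notin\Z$, then $|F|\le C\eps_1/R'^2$ by Lemma \ref{tube}(i). Let $h_1-h$ be the regular solution with boundary values $\chi w$. By Kato's inequality it differs from $\chi w$ by at most $CL\eps_1$.

If $k\in\Z$, then $|F|\le C\eps/R'^2$, and Lemma \ref{tube}(i) gives $\int F\,dx=2\pi b+O(\eps_1)$ on each normal plane. Let $\Pi$ be the Newtonian potential of $F1_{\{|y|<1-s\}}$, and put $h_1=h+\chi w-\Pi$. The bound $|\Pi|\le C\eps\log(2/r)$ gives the $L^2$ estimate. For $r\ge R$, the kernel varies by a factor $1+O(q)$ across the support of $F$ in a normal plane, and its integral along $\Gamma$ is $O(L)$. This proves \eqref{pot}. To obtain \eqref{alpha}, evaluate \eqref{pot} at $r=R$, where
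\[
|\Psi(x,y)-X'|^2=(1+O(R))(|X(y)-X'|^2+R^2).\qedhere
\]
\end{proof}

By Lemma \ref{ext}, $(\gamma,h_1)$ is an $s^{-C}\eps$-model at $(0,1-2s)$. For $s=1/4$, Lemma \ref{tube}(ii) shows that its remainder is bounded by $C\eps L^{-1}\log(2/r)$. We call a model with this property, and its rescalings, \emph{refined}.

\begin{lemma}\label{renew}
Let $0\in\B_u$ and $\eps'\ge\eps^{1+\theta}$. Suppose that $|a_{\pm j}|\le\eps'$ on $\D$ for $j\le k-2$, and that $|w|\le\eps'$ where $r\ge r_1=sL^{-2}$. Then there is a $C\eps'$-model at $(0,1-s)$. Its axis, in $C^3$, and its leading coefficients differ from the old ones by at most $s^{-C}\eps$.
\end{lemma}

\begin{proof}
We may assume $\eps'\le\eps$. Fix $|y_0|\le1-s/2$ and consider the region $\{R\le r\le r_1,\ |y-y_0|_\infty\le cs\}$. For a small $c'$, \eqref{lap} shows that
\[
\varphi=2\eps e^{-cc'L^2}\Big(2-\frac{r^2}{r_1^2}\Big)\sum_i\cosh\frac{c'(y_i-y_{0,i})}{r_1}+\eps^{1+2\theta}(1-r-\log r)
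\]
is superharmonic there. It is at least $\eps$ on the ends, and at most $\eps'$ on $\{y=y_0\}$.

If $k\notin\Z$, then $|w|\le C\eps_1$ on $\{r=R\}$, and we apply the maximum principle to $|w|-\varphi$. If $k\in\Z$, suppose that $w-\varphi$ has its maximum on $\{r=R\}$, away from the ends. There $r\partial_rw\le-\eps^{1+2\theta}$, so $b\le-\eps^{1+2\theta}/2$. Lemma \ref{tube}(ii) then gives $\alpha\le C\eps^{1+3\theta}$, whence $w\le C\eps'$ at that point. The same argument applies to $-w$.

In both cases $|w|\le C\eps'$ for $r\ge R$. Lemma \ref{tube} now gives $\big||u|-|h|\big|\le C\eps'$ for $r\le R$ as well.

Choose $\gamma'$ so that $a_{\pm(k-1)}+ka_{\pm k}e_\pm=0$. It is real on $\R^d$, because $a_{-j}=\overline{a_j}$ there. Lemma \ref{move} provides $h'$ satisfying (ii), and the first inequality of (iii), in Definition \ref{modeldef} with $C\eps'$. Property (iv) is inherited for $r\ge R$. For $(C\eps')^{1/k}<r\le2R$ it follows from \eqref{lead} for $h'$ and Lemma \ref{sep}. The rest of (iii) holds because $0\in\B_u$.
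\end{proof}

\begin{lemma}\label{compare}
Let $(\gamma,h)$ and $(\gamma',h')$ be $\eps$-models at $(0,1)$, with remainders $w$ and $w'$. Then on $(1-s)\D$ we have $|\gamma-\gamma'|\le s^{-C}\eps$ and
\[
|a_{\pm j}-a'_{\pm j}|\le s^{-C}(\|w\|_{L^2}+\|w'\|_{L^2})+\eps^{1+3\theta}\qquad(j\le k-2).
\]
\end{lemma}

\begin{proof}
Suppose that a point of $\Gamma'$ with $|y|\le1/2$ has distance $\ell=C''\eps^{1/k}$ from $\Gamma$. On the ball of radius $c''\ell$ about it, \eqref{lead} for the two models gives
\[
cc''\ell^k-\eps\le\sup|u|\le C\big((c''\ell)^k+\eps\big).
\]
This is impossible for $c''$ small and $C''$ large. By continuity from $y=0$, we get $|\gamma-\gamma'|\le C\eps^{1/k}$ on $B_{1/2}$. The two constants theorem then gives $|\gamma-\gamma'|\le\eps^c$ on $c\D$.

Suppose now that $|\gamma-\gamma'|\le\xi$ on $e^{-t}\D$, where $\eps\le\xi\le\eps^c$ and $t\le C$. Lemma \ref{move} turns $h$ into a regular solution $h''$ for $\gamma'$. For $r\ge C\xi^{1/k}$, both $h+w$ and $h'+w'$ are branches of $u$. They coincide, since both leading coefficients are near $1$. For smaller $r$ we have $|h'|+|h''|\le L^C\xi$. Thus
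\[
\|h''-h'\|_{L^2}\le\|w\|_{L^2}+\|w'\|_{L^2}+\xi^{1+4\theta},
\]
and Lemma \ref{ext} bounds the coefficients of $h''-h'$ accordingly. Those of order $k-1$ give
\begin{equation}\label{boot}
|\gamma-\gamma'|\le s^{-C}(\eps+\xi^{1+4\theta})\quad\text{on }e^{-t-s}\D.
\end{equation}

For $y\in\D_0$, apply the two constants theorem to $(\gamma-\gamma')(e^{-\lambda}y)$ in the strip $\Sigma\setminus(t+s+\Sigma)$. The $(1-\theta)$th power of the bound \eqref{boot} then holds, up to a constant, on $e^{-(1-c)(t+s)}\D$. Iterating, we reach $\xi\le\eps^{1-2\theta}$ and $t\le Cs$. One further application of \eqref{boot} gives $\xi\le s^{-C}\eps$. The coefficients of $h''-h'$ of order at most $k-2$ then give the second estimate. Finally replace $s$ by $cs$.
\end{proof}

\section{Improvement of excess and proof of Theorem \ref{generic}}

We first show that the low coefficients nearly vanish at a branch point of frequency $k$.

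\begin{lemma}\label{vanish}
For each $\beta_0>0$ there is $\eps_*>0$ with the following property. Suppose that $0\in\B_u$, $\N_u(0)=k$ and $N_{u,0}(4)\le k+\eps_*$. Then every refined $\eps$-model at $(0,1)$ with $\eps\le\eps_*$ and tilt at most $\kappa/4$ satisfies $|a_{\pm j}(0)|\le\beta_0\eps$ for $j\le k-2$.
\end{lemma}

\begin{proof}
For a model at scale $\rho$, put
\[
m=\sum_{j\le k-2}\ \sum_{l<k-j}\rho^{j+l-k}|D^la_{\pm j}(0)|.
\]
We may assume that $\beta_0$ is small. We fix $\lambda\ll\beta_0$, and then a small $\bar\eps$ depending on $\lambda$.

Suppose that a refined model has excess $E\le\bar\eps$ and $m\ge\beta_0E$. Let $m'$ be the value of $m$ for the same model at scale $\lambda\rho$. Then
\begin{equation}\label{grow}
m'\ge m/\lambda\ge\beta_0E/\lambda\ge E.
\end{equation}
By Taylor's formula, the normalized coefficients of order $j\le k-2$ at scale $4\lambda\rho$ are at most $C(m'+E)$, with $C$ independent of $\lambda$. Since the model is refined, Lemma \ref{renew} applies at that scale. Following it by Lemma \ref{refine}, we obtain a refined model at scale $\lambda\rho$ of excess $E'=C_1m'$. Here $C_1\ge2$ is independent of $\lambda$ and $\beta_0$.

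Both remainders are $o(E)$ in $L^2$ as $E\to0$. By Lemma \ref{compare}, the new value of $m$ is therefore $m'+o(E)\ge\beta_0E'$. Also $2E\le E'\le C(\lambda)E$, and the tilt grows by at most $C(\lambda)E$.

If the conclusion fails, we can iterate until the excess lies in $[\bar\eps/C(\lambda),\bar\eps]$. The tilt stays below $\kappa/2$. Take a sequence of counterexamples with $\eps_*\to0$, rescale these last models to unit size, and pass to a limit. By (F2), (F3) and Lemma \ref{ext}, we obtain a function homogeneous of degree $k$, together with a refined model of excess $E\in(0,\bar\eps]$ for which \eqref{grow} holds.

By homogeneity, dilating this model gives another one at scale $\lambda$, of excess $E$. Compare it with the restriction of the original model, whose remainder is $o(E)$. Lemma \ref{compare} gives $m'\le CE$, with $C$ independent of $\lambda$. This contradicts \eqref{grow}.
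\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
We may assume $N\ge k+3$. Fix $d-1<\nu'<\nu<d$, and suppose that the set $\mathcal F$ of branch points of frequency $k$ that are not $N$-flat has $\mathcal H^\nu(\mathcal F)>0$.

By \cite[2.10.19]{Fe} there are $Y_0\in\mathcal F$ and $\rho_i\to0$ with $\mathcal H^\nu_\infty(\mathcal F\cap B_{\rho_i}(Y_0))\ge c\rho_i^\nu$. By (F3), a blow-up along these radii has frequency at least $k$ on a set of positive $\mathcal H^\nu$ measure. By (F4) it is a rotated multiple of $P_0$.

Let $c_0$ be a small constant. After normalizing, we may thus assume that $Y_0=0$, that $\mathcal H^\nu_\infty(\mathcal F\cap B_{c_0})\ge c$, and that $u$ is as close to $\{\pm P_0\}$ on $B_8$ as we wish. By Lemma \ref{sep}, $(0,P_0)$ is a model at $(0,1)$ of arbitrarily small excess $E_0$. Every $Y\in\mathcal F\cap B_{2c_0}$ has $N_{u,Y}(4)$ arbitrarily close to $k$.

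\emph{A tree of models.} Starting from this root, we construct a tree. Each node is a model at some $(Y,\rho)$ with $Y\in\mathcal F$. It has an excess $E$ and a weight $p$, with $p=1$ at the root. Its children will be models at points $(Y',\rho')$ such that the balls $B_{c_0\rho'}(Y')$ cover $\mathcal F\cap B_{c_0}\cap B_{c_0\rho}(Y)$. Put $A=(N+k)/(\nu-\nu')$ and fix a small $\lambda_0$.

Given a node, refine its model and rescale to $\rho=1$. The map $f=(a_{\pm j}/E)_{j\le k-2}$ is holomorphic and bounded by $C$ on the complex ball of radius $8c_0$. There are two cases.

\emph{Case I: $|f|\le\lambda_0^{N+2A+k+1}$ on the complex ball of radius $4c_0$.} Lemma \ref{renew} gives models of scale $\lambda_0\rho$ and excess $\lambda_0^{N+2A}E$ at the relevant points of $\mathcal F$. These points lie very close to the axis, so $\lambda_0^{-d-1}$ children suffice. Give each the weight $\lambda_0^{d+1}p$.

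\emph{Case II: otherwise.} Then $f$ belongs to a compact family of nonzero holomorphic maps. Each member has a real zero set of dimension at most $d-1$. By compactness there are $\beta_0,\lambda_1>0$, independent of the node, such that $\{|f|\le C\beta_0\}\cap\bar B_{c_0}$ is covered by balls of radii $c_0\lambda_{(l)}/4$ with
\[
\lambda_1\le\lambda_{(l)}\le\lambda_0,\qquad\sum_l\lambda_{(l)}^{\nu'}\le1.
\]
By Lemma \ref{vanish}, the relevant points of $\mathcal F$ project into this set. Restricting the model gives children of scales $\lambda_{(l)}\rho$ and excess $\lambda_{(l)}^{-k}E$. Give them the weights $\lambda_{(l)}^{\nu'}p$.

\emph{Stopping.} In both cases the total weight does not increase. Put $Q=\rho^\nu/p$. The choice of $A$ ensures that $EQ^A\rho^{-N}$ does not increase from a node to a child. Fix a small $Q_0$, and stop at a node when $Q\le Q_0$. At all other nodes
\begin{equation}\label{decay}
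E\le E_0Q_0^{-A}\rho^N .
\end{equation}
If $E_0$ is small enough, \eqref{decay} keeps the excess and the tilt small, so the construction is justified at every step. The stopped nodes satisfy $\sum\rho^\nu\le Q_0$. For small $Q_0$, some $Y\in\mathcal F$ therefore lies in the balls along an infinite branch.

Consecutive scales on this branch have bounded ratios. By restriction we obtain $O(\rho^{N+k})$-models at $(Y,\rho)$ for all small $\rho$. Summing the corrections with the help of \eqref{decay} shows that $D^2\gamma$, $D^3\gamma$ and $Da_{\pm k}$ stay bounded. It also shows that the tangent planes and leading coefficients converge at rate $O(\rho)$.

Normalize so that the limits are $\{x=0\}$ and $1$, and write the axes as graphs in the new coordinates. This shrinks the scales by a constant factor, reparametrizes $\Gamma$, and multiplies $a_{\pm j}$ by bounded holomorphic factors coming from the rotation of the normal frame. The tilt is now $O(\rho)$. Using \eqref{lead} for the model of scale $|X-Y|^{1/2}$, we get $|u|=|P_0|+o(|X-Y|^k)$. So $Y$ is $N$-flat, which is a contradiction.
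\end{proof}

\section{A three scales inequality}

\begin{prop}\label{three}
There is an absolute constant $C_*$ with the following property. Let $0<\beta<1/100$, let $\eta$ be small depending on $\beta$ and $n$, and then let $\eps_0$ be small. Suppose that $0\in\B_u$, and that $u$ has an $\eps$-model $(\gamma,h)$ at $(0,1)$ and an $\eps e^{-\Lambda}$-model at $(0,e^{-T})$, both of tilt at most $\kappa/2$. Assume that $\eps\le\eps_0$ and
\begin{gather*}
L^{1/2}\le\Lambda\le\theta L/2,\qquad L^{-1}\le T\le\eps_0\Lambda,\\
\kappa_1:=\sup_\D(|D\gamma|+|D^2\gamma|)\le\eps_0(1+T)^{-2}.
\end{gather*}
Put $\vartheta=\beta(1+T)^{-1/8}$. Then $u$ has an $\eps e^{-(1/2-C_*\vartheta)\Lambda}$-model at $(0,e^{-T/2})$. Its axis, in $C^3$, and its leading coefficients differ from those of $(\gamma,h)$ by at most $\eps^{1/2}$.
\end{prop}

\begin{proof}
Put
\[
s=L^{-2},\quad\tau=\Lambda/T,\quad\delta=\vartheta T,\quad T'=4T\vartheta^{-1/2},\quad\mu_1=\tau\vartheta/T .
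\]
We write $\mathsf M$ for any quantity bounded by $\eps e^{C\vartheta\Lambda}$ with $C$ absolute. Factors $L^C$ and $e^{C\delta}$ are at most $e^{\vartheta\Lambda}$, so they can be absorbed in $\mathsf M$. Factors $e^{CT}$ will only multiply errors that are superlinear in $\eps$. The hypotheses give
\[
s,\ 1/\tau,\ \kappa_1T'^2\ll\delta,\qquad\kappa_1T'\ll\min\{\delta,1\},\qquad\tau\kappa_1\ll\mu_1 .
\]
We choose $\eta$ so that $\min\{\eta T',\log2K\}<\delta/2$ for every $T>0$. The second entry works for $T\ge T_0(\beta,n)$, and the first works for $T\le T_0$ if $\eta$ is small. By \eqref{rot},
\begin{equation}\label{incl}
e^{-\zeta}\D\subseteq e^{-\Re\zeta+\delta/2}\D\qquad(|\Im\zeta|\le T').
\end{equation}

Let $h_1$ and $b$ be as in Lemma \ref{refine}. On $\Gamma$ use the coordinates $y=e^{-t}\omega$ with $\omega\in S^{d-1}$, and the measure $|y|^{-d}d\mathcal H^d$, which is comparable to $dt\,d\omega$. Write $Sb=\int\mathsf h_\sigma\,d\sigma$, where $\mathsf h_\sigma$ is the potential of the slice $t=\sigma$. Let $\|b(\sigma)\|$ be the $L^2(d\omega)$ norm on that slice, and put
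\[
h^{\sigma}=h_1+\int_0^\sigma\mathsf h_{\sigma'}\,d\sigma'.
\]
When $k\notin\Z$ we have $b=0$, and Steps 3 and 4 below are not needed.

\emph{Step 1: consequences of the inner model.} Let $(\gamma',h')$ be the inner model, with remainder $w'$. By Lemma \ref{compare}, the two axes are within $L^Ce^{CT}\eps\ll R$ of each other on $e^{-T-s}\D$. If $k\in\Z$, then $w=w'+(h'-h)$, where $h'-h$ is harmonic across the axis and is $O(\eps)$. Interior estimates at $r=R$ give
\begin{equation}\label{binner}
|b|\le C\eps e^{-\Lambda}\qquad(t\ge T+\delta).
\end{equation}
Thus $(\gamma,h^{T+\delta})$ is an $L^C\eps$-model at scale $e^{-T-\delta-s}$, and by \eqref{pot} its remainder is at most $CL\eps e^{-\Lambda}$ for $r\ge R$. A second application of Lemma \ref{compare} gives
\begin{equation}\label{ainner}
e^{-j(T+2\delta)}\big|a_{\pm j}[h^{T+\delta}]\big|\le L^C\eps e^{-\Lambda}\quad\text{on }e^{-T-2\delta}\D\qquad(j\le k-2),
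\end{equation}
where square brackets indicate the solution whose coefficients are taken.

\emph{Step 2: Carleman's formula.} Let $\psi(t)=\tau(t+2\vartheta t^2/T)$. On $[0,T+6\delta]$ we have $\tau\le\psi'\le2\tau$ and $\psi\le(1+10\vartheta)\Lambda$. For fixed $t$, the function $W(\zeta)=\exp(\psi'(t)\zeta+\mu_1\zeta^2)$ satisfies
\begin{equation}\label{W}
|W(\zeta)|=\exp\big(\psi(t+\Re\zeta)-\psi(t)-\mu_1|\zeta|^2\big).
\end{equation}
Define
\[
If=\frac1{2\pi i}\int f(\zeta)W(\zeta)\,\frac{d\zeta}{\zeta},
\]
the integral being taken upward along $t+\Re\zeta=T+6\delta$, $|\Im\zeta|\le T'$. Moving the contour to the left past $0$ produces the residue $f(0)$.

On all the contours used below, $\int|d\zeta|/|\zeta|\le C\log L$. On the horizontal segments $|\Im\zeta|=T'$ we have $e^{\psi(t)}|W|\le e^{-14\Lambda}$. These segments contribute at most $\eps$ to the weighted estimates, and we do not mention them again.

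\emph{Step 3: a kernel estimate.} Let $t\in J=[5\delta,T+\delta]$ and $\omega\in S^{d-1}$. Let $\mathsf g=I+D\gamma^TD\gamma$ be the induced metric at $e^{-t}\omega$. Define $v=v(\omega)=O(\kappa_1)$ and a complex curve normal to the slice by
\[
\omega-v=\frac{\mathsf g^{-1}\omega}{\omega\cdot\mathsf g^{-1}\omega},\qquad y_\omega(\zeta)=e^{-t-\zeta}(\omega+\zeta v).
\]
By \eqref{incl}, $y_\omega(\zeta)\in e^{-t-\Re\zeta+\delta}\D$ throughout the relevant rectangle. Put $F_\sigma(\zeta,\omega)=\mathsf h_\sigma(X(y_\omega(\zeta)))$ for $2\delta\le\sigma\le T+\delta$. We claim that $F_\sigma$ is holomorphic where
\begin{equation}\label{parab}
\Re\zeta\ge\sigma-t+\tau^{-1}+C_2\kappa_1\big((\sigma-t)^2+|\Im\zeta|^2\big),
\end{equation}
with $C_2$ a large constant, and that there
\begin{equation}\label{kernel}
\|F_\sigma(\zeta,\cdot)\|_{L^2(d\omega)}\le C\tau\log L\,\|b(\sigma)\|.
\end{equation}

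To prove this, rescale so that $t=0$. Put $p=\Re\zeta-\sigma$ and $\ell=|\zeta|+|\sigma|+p$. Suppose first that $\ell$ is small. Cover $S^{d-1}$ with bounded overlap by caps of radius $\ell$, and consider one with centre $\omega_0$.

For sources $\omega'$ with $|\omega'-\omega_0|\ge C\ell$, the kernel is holomorphic and $O(|\omega-\omega'|^{-d})$. By Schur's test these sources contribute an operator of norm at most $C/\ell\le C\tau$.

For the remaining sources, let $X_0=X(\omega_0)-DX(\omega_0)(\omega_0-v(\omega_0))$ and $R_0=|X(\omega_0)-X_0|$. For $\omega$ in the cap and real $y$ within $C\ell$ of $\omega_0$,
\begin{equation}\label{osc}
\begin{split}
X(y_\omega(\zeta))-X_0&=e^{-\zeta}\big(X(\omega)-X_0+O(\kappa_1\ell^2)\big),\\
|X(y)-X_0|&=R_0|y|\big(1+O(\kappa_1\ell^2)\big).
\end{split}
\end{equation}
Indeed, both errors vanish to first order at $\omega_0$, the second by the choice of $v$, and their second derivatives are $O(\kappa_1)$. If $\ell$ is not small, treat the whole sphere as one cap, with $X_0=X(0)$ and $R_0=1$. Then \eqref{osc} holds with errors $O(\kappa_1(1+|\zeta|))$. In either case \eqref{parab} makes the errors a small fraction of $\min\{p,1\}$.

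Translate and rescale once more. The potential $f$ of these sources is now harmonic in the unit ball. We must evaluate it at $e^{-i\Im\zeta}(Z(\omega)+Z')$, where $Z(\omega)$ is real and lies at depth comparable to $\min\{p,1\}$, and $Z'\in\C^n$ is a small fraction of that depth. If $p\ge1$ the bound is immediate, so let $p\le1$.

By the expansion in spherical harmonics, $f(e^{-i\Im\zeta}\,\cdot)$ is harmonic and has the same $L^2$ norm as $f$ on every concentric sphere. Apply the interior analytic estimate on balls of radius $cp$, and integrate over the $(d-1)$-dimensional cap. This gives holomorphy, and bounds the squared norm on the cap by $Cp^{-2}\sup\|f\|^2_{L^2(\partial B)}$. The supremum is over concentric spheres at depth comparable to $p$.

For $Z$ on such a sphere, the integral of the kernel over the source slice is at most $C/(p+\operatorname{dist}(Z,\text{slice}))$. The slice has codimension two relative to the sphere. Cauchy--Schwarz therefore gives
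\[
\|f\|_{L^2(\partial B)}^2\le C\int_{|x|\le C}\frac{dx_1dx_2}{(p+|x|)^2}\int|b|^2\le C\log(2/p)\int|b|^2,
\]
where $b$ is integrated over the sources under consideration. Since $p\ge1/\tau\ge L^{-2}$, summing over the caps proves \eqref{kernel}.

\emph{Step 4: the weighted estimate for $b$.} We claim that
\begin{equation}\label{carleman}
\|e^\psi b\|_{L^2(0\le t\le T+\delta)}\le\mathsf M .
\end{equation}
The part $t\le5\delta$ is at most $\mathsf M$, because $|b|\le\eps$. For $t\in J$, apply $I$ to
\[
h^{T+\delta}(X(y_\omega(\zeta)))=h^{2\delta}(X(y_\omega(\zeta)))+\int_{2\delta}^{T+\delta}F_\sigma\,d\sigma .
\]
By \eqref{ainner} with $j=0$ and \eqref{W}, the left side contributes at most $\mathsf Me^{-\psi(t)}$. The trace of $h^{2\delta}$ is at most $L^C\eps$ on $e^{-3\delta}\D$. Moving its contour to $t+\Re\zeta=4\delta$ gives its value at $\zeta=0$, up to $\mathsf Me^{-\psi(t)}$.

If $\sigma<t-2/\tau$, move the contour for $F_\sigma$ to the curve of equality in \eqref{parab}. This picks up $F_\sigma(0)$. For the other $\sigma$, move it to the translate of that curve by $2/\tau$, which lies to the right of the pole. On these curves, since $\tau\kappa_1\ll\mu_1$,
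\[
|W|\le Ce^{\psi(\sigma)-\psi(t)}e^{-\mu_1(\sigma-t)^2/4}.
\]
Put $\mathcal R=h^{t-2/\tau}(X(e^{-t}\omega))$, which is the sum of the residues. By \eqref{kernel} and Young's inequality,
\begin{equation}\label{Rest}
\|e^\psi\mathcal R\|_{L^2(J)}\le C\tau\mu_1^{-1/2}(\log L)^2\|e^\psi b\|_{L^2(J)}+\mathsf M\le L^{2/3}\|e^\psi b\|_{L^2(J)}+\mathsf M .
\end{equation}
Here we used $\tau\mu_1^{-1/2}=(\Lambda/\vartheta)^{1/2}\le CL^{9/16}$.

For sources with $\sigma<t-2/\tau$, replacing $R$ by $0$ in $G_R$ makes an error at most $\eps^{1+3\theta}$. Sources with $\sigma>T+\delta$ are controlled by \eqref{binner}. Those with $t-2/\tau\le\sigma<5\delta$ are controlled by $|b|\le\eps$. Hence \eqref{alpha} becomes
\[
\alpha=\mathcal R-G_R\big(b\,1_{\{\sigma\in J,\ \sigma\ge t-2/\tau\}}\big)+\mathcal R',\qquad\|e^\psi\mathcal R'\|_{L^2(J)}\le\mathsf M .
\]

Multiply by $e^{2\psi}b$ and integrate over $J$. In terms of $\tilde b=e^\psi|y|^{-d/2}b$ and the measure $\mathcal H^d$, the middle term is minus the quadratic form with kernel
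\[
c_n(|X-X'|^2+R^2)^{-d/2}\,\mathcal E(t,\sigma),\qquad\mathcal E=e^{\psi(t)-\psi(\sigma)+d(t-\sigma)/2}1_{\{\sigma\ge t-2/\tau\}}.
\]
If $\mathcal E$ is replaced by $e^{-\tau|t-\sigma|}$, this kernel is positive semidefinite. It is then the product of a superposition of Gaussians with a positive definite function of $t-\sigma$. Moreover
\[
\big|\mathcal E-e^{-\tau|t-\sigma|}\big|\le C\tau|t-\sigma|e^{-\tau|t-\sigma|},
\]
while the first factor acts between the slices $\sigma$ and $t$ with norm at most $C(1+|t-\sigma|^{-1})$. So the replacement changes the form by at most $C\|e^\psi b\|^2_{L^2(J)}$.

Combining this with \eqref{Rest} and Lemma \ref{tube}(ii), we obtain
\[
cL\|e^\psi b\|_{L^2(J)}^2\le CL^{2/3}\|e^\psi b\|_{L^2(J)}^2+\mathsf M\|e^\psi b\|_{L^2(J)}+\eps^2 .
\]
This proves \eqref{carleman}.

\emph{Step 5: the middle scale.} Let $j\le k-2$ and $y_*\in e^{-T/2+\delta}\D$. With $t=T/2$, apply $I$ to
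\[
e^{-j(t+\zeta)}a_{\pm j}[h^{T+\delta}](e^{-\zeta}y_*).
\]
By \eqref{incl} and \eqref{ainner}, the result is at most $\mathsf Me^{-\Lambda/2}$.

Decompose $h^{T+\delta}$ as in Step 4. By Lemma \ref{ext} and \eqref{incl}, the term coming from $\mathsf h_\sigma$ is holomorphic and bounded by $L^C\|b(\sigma)\|$ for $t+\Re\zeta\ge\sigma+3\delta$. The term coming from $h^{2\delta}$ is bounded by $L^C\eps$ for $t+\Re\zeta\ge5\delta$, and we move its contour to that line.

If $\sigma\le T/2-4\delta$, move the contour for $\mathsf h_\sigma$ to $t+\Re\zeta=\sigma+3\delta$, past the pole. Otherwise move it to $t+\Re\zeta=\sigma+5\delta$, to the right of the pole. By \eqref{W} and \eqref{carleman}, the new contour integrals total at most $\mathsf Me^{-\Lambda/2}$. The residues therefore satisfy
\[
e^{-jT/2}\big|a_{\pm j}[h^{T/2-4\delta}]\big|\le\mathsf Me^{-\Lambda/2}\quad\text{on }e^{-T/2+\delta}\D .
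\]

The pair $(\gamma,h^{T/2-4\delta})$ is an $L^C\eps$-model at scale $e^{-T/2}/(1-s)$. For $r\ge e^{-T/2}L^{-5}$, its remainder is the potential of the sources with $\sigma>T/2-4\delta$, plus $O(\eps^{1+4\theta})$. By \eqref{binner} and \eqref{carleman}, this is at most $\mathsf Me^{-\Lambda/2}$. Lemma \ref{renew} now gives the required model.
\end{proof}

\section{Unique continuation and proof of Theorem \ref{ucp}}\label{last}

Normalize as in Definition \ref{flatdef}. Call a model at $(0,\rho)$ \emph{admissible} if
\[
|D\gamma|,\ |a_{\pm k}-1|\le\kappa/2-\rho,\qquad\rho|D^2\gamma|,\ \rho^2|D^3\gamma|\le\rho^{1/2}.
\]
Let $\Phi(t)$ be the supremum of $\log(1/\eps)$ over all admissible $\eps$-models at $(0,e^{-t})$. Restriction preserves admissibility, so $\Phi$ is nondecreasing. Since $0$ is $N$-flat for every $N$, we have $\Phi(t)/t\to\infty$.

If an admissible model has excess at most $\rho$, then comparison with a model from Definition \ref{flatdef}, by Lemma \ref{compare}, gives $|D\gamma(0)|\le C\rho$. Hence, after rescaling, such a model has
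\begin{equation}\label{k1}
\kappa_1\le C\rho^{1/2}.
\end{equation}

We claim that $\Phi(t)=\infty$ for some $t$. Suppose not. There are then arbitrarily large $t_0$ with
\[
\Phi\big(t_0+\Phi(t_0)^{-1/2}\big)\le2\Phi(t_0),
\]
since otherwise $\Phi$ would become infinite in finite time (Borel's argument). Fix such a $t_0$, sufficiently large.

Define $g$ by $g''(x)=(1+x)^{-9/8}$ and $g(0)=g'(0)=0$. Then $g(x)$ is comparable to $\min\{x,x^2\}$, and $1\le xg'/g\le2$. The ratio $\Phi(t_0+x)/g(x)$ tends to infinity both as $x\to0$ and as $x\to\infty$. Let $A>0$ be its infimum, so that $A\le C\Phi(t_0)^2$.

Take any $x$ at which the ratio is at most $2A$. Such $x$ form a bounded set, and they satisfy $x\ge c\Phi(t_0)^{-1/2}$. Put
\[
T=\theta x/100,\qquad t=t_0+x-T/2,\qquad L_\pm=Ag(x\pm T/2),\qquad\Lambda=L_+-L_- .
\]
By the definition of $A$, there are an admissible $2e^{-L_-}$-model at scale $e^{-t}$ and an admissible $2e^{-L_+}$-model at scale $e^{-t-T}$. Also
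\[
L_-\ge\Phi(t_0+x)/4,\qquad\theta L_-/200\le\Lambda\le\theta L_-/20 .
\]
In particular $L_-/t$ is as large as we wish. Together with \eqref{k1}, this verifies the hypotheses of Proposition \ref{three} after rescaling by $e^{-t}$.

The resulting model is admissible. Indeed, passing from scale $e^{-t}$ to $e^{-t-T/2}$ relaxes each constraint by at least $ce^{-t}/L$ in the rescaled variables, and this exceeds $\eps^{1/2}$. Therefore
\[
\Phi(t_0+x)\ge\tfrac12(L_-+L_+)-C_*\beta(1+T)^{-1/8}\Lambda-\log2 .
\]
On the other hand, the convexity of $g$ gives
\[
\tfrac12(L_-+L_+)\ge Ag(x)+c_*\theta(1+x)^{-1/8}\Lambda,
\]
with $c_*>0$ absolute.

We now fix $\beta$ to be a sufficiently small absolute multiple of $\theta^{9/8}$. This also fixes $\eta$ and $\kappa$, in terms of $n$ and $k$ only. The convexity gain then dominates both errors, and
\[
\Phi(t_0+x)\ge\big(1+c(1+x)^{-1/8}\big)Ag(x).
\]
Since the points $x$ considered form a bounded set, this contradicts the definition of $A$ as an infimum. The claim follows.

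Thus at some fixed scale there are $\eps$-models with $\eps\to0$. By Montel's theorem and Lemma \ref{ext}, a subsequence converges to an analytic axis $\Gamma$ through $0$ and a regular solution $h$. Off $\Gamma$ we have $u=\{\pm h\}$, and
\[
h=2\Re(a_kz^k)+O(r^{k+1}),\qquad a_k\neq0 .
\]
If $k$ were an integer, $h$ would be harmonic across $\Gamma$, contrary to $0\in\B_u$. So $k\notin\Z$. Near $0$ we then have $\B_u=\{u=Du=0\}=\Gamma$, and $\N_u=k$ on $\Gamma$. \qed

\end{document}
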